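\documentclass{amsart}
\usepackage{amsmath,amssymb,combelow,enumitem}

\numberwithin{equation}{section}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{definition}[subsection]{Definition}

\def\BC{\mathbb{C}} \def\BF{\mathbb{F}} \def\BK{\mathbb{K}} \def\BN{\mathbb{N}}
\def\BQ{\mathbb{Q}} \def\BR{\mathbb{R}} \def\BZ{\mathbb{Z}}
\def\CA{\mathcal{A}} \def\CB{\mathcal{B}} \def\CO{\mathcal{O}}
\def\CR{\mathcal{R}} \def\CS{\mathcal{S}}
\def\fn{\mathfrak{n}} \def\sE{\mathsf{E}} \def\sF{\mathsf{F}}
\def\bc{\boldsymbol{c}} \def\bk{\boldsymbol{k}} \def\bl{\boldsymbol{l}}
\def\bm{\boldsymbol{m}} \def\bn{\boldsymbol{n}} \def\bz{\boldsymbol{z}}
\def\bs{\boldsymbol{\varsigma}} \def\bth{\boldsymbol{\theta}} \def\bzero{\boldsymbol{0}}
\def\nn{\BN^I}
\DeclareMathOperator{\Aut}{Aut}
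\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\hdeg}{hdeg}
\DeclareMathOperator{\vdeg}{vdeg}

\begin{document}

\title{Slope subalgebras for quivers and Borcherds algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We identify every factor in the slope factorization of the shuffle algebra of a (doubled) quiver, and of its universal $R$-matrix. The subalgebra of slope $\bm$ is a quantum Borcherds algebra, which deforms the part of the BPS Lie algebra in the degrees $\bn$ with $\bm\cdot\bn\in\BZ$. This proves Negu\cb t's conjecture on Kac polynomials, extends it to all slopes, and gives a formula of Khoroshkin-Tolstoy type for an arbitrary quiver.
\end{abstract}

\maketitle

\section{Introduction}

Let $Q$ be a finite quiver, possibly with loops and multiple edges, and let $I$ and $E$ be its sets of vertices and edges. Its double shuffle algebra:
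$$
\CA=\CA^+\otimes(\text{Cartan part})\otimes\CA^-
$$
is defined over $\BF=\BQ(q,t_e)_{e\in E}$. In \cite{N}, Negu\cb t attached to every slope $\bm$ a pair of subalgebras $\CB^\pm_{\bm}\subset\CA^\pm$, whose double $\CB_{\bm}$ has an off-diagonal $R$-matrix $\CR'_{\bm}$. His main theorem gives, for any $\bth\in\BQ_{>0}^I$, the factorizations:
\begin{equation}
\label{eqn:old}
\CA^\pm\cong\bigotimes_r^{\rightarrow}\CB^\pm_{\bm+r\bth}\qquad\text{and}\qquad\CR'=\prod_r^{\rightarrow}\CR'_{\bm+r\bth}
\end{equation}
These formulas do not say what the factors are, or even how large they are. We will determine them.

Let $A_{Q,\bn}$ be the Kac polynomial of $Q$ in dimension $\bn\in\nn$, and let $\fn_Q$ be the positive half of the BPS Lie algebra of $Q$, with its homological grading forgotten. By \cite{Dav,DHS}, $\fn_Q$ is the positive half of a Borcherds algebra and $\dim\fn_{Q,\bn}=A_{Q,\bn}(1)$. For any $\bm\in\BR^I$, consider the Lie subalgebra:
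$$
\fn_{\bm}=\bigoplus_{\bm\cdot\bn\in\BZ}\fn_{Q,\bn}
$$

\begin{theorem}
\label{thm:main}
For any quiver $Q$ and any $\bm\in\BR^I$, the following hold.
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item The graded dimension of $\CB^+_{\bm}$ is:
$$
\sum_{\bn\in\nn}\dim\CB_{\bm|\bn}\,\bz^{\bn}=\prod_{\bn\neq\bzero,\ \bm\cdot\bn\in\BZ}(1-\bz^{\bn})^{-A_{Q,\bn}(1)}
$$
\item $\fn_{\bm}$ is the positive half of a Borcherds algebra, and there is an isomorphism:
$$
\CB^+_{\bm}\cong U_q(\fn_{\bm})
$$
with the algebra defined by the quantum Serre relations \eqref{eqn:serre}. It matches a basis of primitive elements with the Chevalley generators, and $\CR'_{\bm}$ with the quasi-$R$-matrix $\Theta_{\bm}$ of $U_q(\fn_{\bm})$.
\end{enumerate}
Consequently, the factorizations \eqref{eqn:old} take the form:
$$
\CA^+\cong\bigotimes_{r\in\BR}^{\rightarrow}U_q(\fn_{\bm+r\bth})\qquad\text{and}\qquad\CR'=\prod_{r\in\BR}^{\rightarrow}\Theta_{\bm+r\bth}
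$$
\end{theorem}

For generic $\bm$ there are only three kinds of factors, and we obtain an analogue for all quivers of the formula of \cite{KT} for quantum affine algebras. Below, $(\cdot,\cdot)$ is the Cartan form of $Q$, while $\sE_a$ and $\sF_a$ are dual generators of the two halves of a factor.

\begin{theorem}
\label{thm:rays}
Suppose that $1$ and the entries of $\bm$ are linearly independent over $\BQ$. Then the factors in \eqref{eqn:old} are indexed by the indivisible vectors $(\alpha,d)\in(\nn\backslash\bzero)\times\BZ$, in increasing order of $\frac{d-\bm\cdot\alpha}{\bth\cdot\alpha}$, and they are as follows.
\begin{itemize}[leftmargin=*]
\item If $(\alpha,\alpha)>0$, the factor is trivial unless $\alpha$ is a real root. In that case it is $\BF[\sE]$, with $R$-matrix:
$$
\sum_{k\geq0}\frac{\sE^k\otimes\sF^k}{\prod_{p=1}^k(1+q^{-1}+\dots+q^{1-p})}
$$
\item If $(\alpha,\alpha)=0$, it is a polynomial algebra with $A_{Q,k\alpha}(1)$ generators of degree $k\alpha$ for each $k\geq1$, and its $R$-matrix is $\exp\left(\sum_a\sE_a\otimes\sF_a\right)$.
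\item If $(\alpha,\alpha)<0$, it is a free algebra with $p_k$ generators of degree $k\alpha$, where:
$$
1-\sum_{k\geq1}p_kz^k=\prod_{k\geq1}(1-z^k)^{A_{Q,k\alpha}(1)}
$$
Its $R$-matrix is $\sum_{w,w'}(\Gamma^{-1})_{w'w}\sE_w\otimes\sF_{w'}$, where $w,w'$ run over words in the generators and $\Gamma$ is the $q$-symmetrizer \eqref{eqn:words}.
\end{itemize}
\end{theorem}

The case $\bm=\bzero$ of part (a) is \cite[Conjecture 4.5]{N}. Part (b) confirms, for all quivers, an expectation of Okounkov and Schiffmann recorded in \cite{NC}. At $\bm=\bzero$, it also proves the conjecture of \cite{Zhu} that $\CB^+_{\bzero}$ deforms $U(\fn_Q)$, and the count of primitive elements predicted in \cite[Remark 4.6]{N}. Our isomorphism depends on a choice of primitive elements; we do not show that it is induced by the degeneration from $K$-theory to cohomology.

The factors were known for finite type quivers, for the Jordan quiver \cite{BS} and for cyclic quivers \cite{NT}. Since \cite{N} appeared, \eqref{eqn:old} has been extended to general quantum loop algebras (see \cite{NC}), studied over the integers \cite{Int,Zhu}, and matched with the geometric factorization of the $R$-matrix \cite{Zhu}. Generation of $\CB_{\bm}$ by primitive elements is stated in \cite[Theorem 3.9]{Zhu}; we will obtain it independently. The closest results to part (a) are the computation of the topological $K$-theory of quasi-BPS categories by BPS cohomology \cite{PT}, which is its geometric counterpart, and the formulas for Kac polynomials in terms of additive shuffle algebras \cite{JN2,MW}. We do not use these results.

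In Section \ref{sec:shuffle}, we collect what we need from \cite{N,NW}. In Section \ref{sec:kac}, we prove part (a) by comparing the slope filtration with an algebra whose Hilbert series is Hua's formula. In Section \ref{sec:positive}, we show that the Hopf pairing is positive definite when $|t_e|^2=q$. This allows us to apply the method of Sevenhant and Van den Bergh \cite{SV} in Section \ref{sec:borcherds}, where we prove part (b). In Section \ref{sec:consequences}, we prove Theorem \ref{thm:rays}, answer the graded form of \cite[Problem 4.2]{N} in the negative, and extend our results to special values of the parameters.

\section{The shuffle algebra and its slope subalgebras}
\label{sec:shuffle}

\subsection{}
We let $0\in\BN$, write $\bs^i$ for the standard basis of $\BZ^I$, and put $|\bn|=\sum_in_i$. If $\#_{ij}$ is the number of edges from $i$ to $j$, we set:
$$
\langle\bk,\bl\rangle=\sum_{i,j}k_il_j\#_{ij}\qquad\text{and}\qquad(\bk,\bl)=2\bk\cdot\bl-\langle\bk,\bl\rangle-\langle\bl,\bk\rangle
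$$
The doubled quiver has an extra arrow $e^*$ opposite to each edge $e$, with parameter $t_{e^*}=q/t_e$. The letter $\gamma$ will always denote an arrow of the doubled quiver. We write $\doteq$ for equality up to a non-zero constant times a monomial. Let:
\begin{align*}
\zeta_{ij}(x)&=\left(\frac{1-x/q}{1-x}\right)^{\delta_{ij}}\prod_{e:i\to j}\left(\frac1{t_e}-x\right)\prod_{e:j\to i}\left(1-\frac{t_e}{qx}\right)\\
&\doteq\left(\frac{1-x/q}{1-x}\right)^{\delta_{ij}}\prod_{\gamma:i\to j}(1-t_\gamma x)
\end{align*}
Consider Laurent polynomials in $\{z_{ia}\}_{i\in I,1\leq a\leq n_i}$ which are symmetric in the variables of each \textbf{color} $i$. The shuffle product $F*F'$ is the sum, over all ways to distribute the variables between $F$ and $F'$, of the expressions:
$$
F\cdot F'\cdot\prod_{z_{ia}\text{ in }F}\ \prod_{z_{jb}\text{ in }F'}\zeta_{ij}\left(\frac{z_{ia}}{z_{jb}}\right)
$$
The \textbf{shuffle algebra} $\CS=\bigoplus_{\bn}\CS_{\bn}$ consists of those $F$ satisfying the wheel conditions:
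\begin{equation}
\label{eqn:wheel}
F\big|_{z_{i2}=qz_{i1}}\quad\text{is divisible by}\quad\prod_{\gamma:i\to j}(z_{jb}-t_\gamma z_{i1})
\end{equation}
for all $i$ and all variables $z_{jb}$ other than $z_{i1},z_{i2}$. It is generated by the monomials $z_{i1}^d$ in one variable \cite[Theorem 1.2]{NW}. We put $\CA^+=\CS$ and $\CA^-=\CS^{\text{op}}$, and denote the generators of $\CA^-$ by $f_{i,d}$. An element of $\CS_{\bn}$ has $\hdeg=\pm\bn$ in $\CA^\pm$, and $\vdeg$ is its homogeneous degree.

\subsection{}
There is a non-degenerate pairing $\CA^+\otimes\CA^-\to\BF$ between opposite degrees:
\begin{equation}
\label{eqn:pairing}
\langle F,f_{i_1,d_1}\cdots f_{i_n,d_n}\rangle=\int_{|z_1|\ll\dots\ll|z_n|}\frac{z_1^{d_1}\cdots z_n^{d_n}F(z_1,\dots,z_n)}{\prod_{a<b}\zeta_{i_ai_b}(z_a/z_b)}
\end{equation}
Here $z_a$ has color $i_a$, and all integrals are taken against the normalized Haar measure. We normalize the pairing by \eqref{eqn:pairing}, which absorbs the constants $\gamma_i$ of \cite{N} into the $f_{i,d}$.

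For every $G\in\CA^-$, there is a unique operator $\partial_G$ on $\CA^+$ such that:
$$
\langle\partial_GF,G'\rangle=\langle F,GG'\rangle\qquad\text{for all }G'\in\CA^-
$$
Indeed, \eqref{eqn:pairing} shows that for a generator we may take:
\begin{equation}
\label{eqn:partial}
(\partial_{f_{i,d}}F)(w)=\int_{|z|\ll|w_b|}\frac{z^dF(z,w)}{\prod_b\zeta_{ij_b}(z/w_b)}
\end{equation}
where $z$ has color $i$, and the other variables $w_b$ have colors $j_b$. This expression satisfies \eqref{eqn:wheel} because the coefficients of $F$ in $z$ do. In general, $\partial_G$ is a linear combination of compositions of the operators \eqref{eqn:partial}.

\subsection{}
Let $\bm\in\BR^I$. An element of $\CS_{\bn}$ has \textbf{slope} $\leq\bm$ in $\CA^+$, respectively $\CA^-$, if the total degree of each of its monomials in any $\bk$ of the variables is:
\begin{equation}
\label{eqn:slope}
\leq\bm\cdot\bk+\langle\bk,\bn-\bk\rangle,\qquad\text{respectively}\qquad\geq-\bm\cdot\bk-\langle\bn-\bk,\bk\rangle
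\end{equation}
Such elements form $\CA^\pm_{\leq\bm}$. Those with $\vdeg=\pm\bm\cdot\bn$ form $\CB_{\bm|\pm\bn}$, and $\CB^\pm_{\bm}=\bigoplus_{\bn}\CB_{\bm|\pm\bn}$. For $\bk\in\BZ^I$, multiplication by $\prod_{i,a}z_{ia}^{k_i}$ is a \textbf{shift} isomorphism $\CB^+_{\bm}\cong\CB^+_{\bm+\bk}$.

Consider the bicharacter determined by:
$$
\chi(\bs^i,\bs^j)=q^{\delta_{ij}}\prod_{e:i\to j}\frac1{t_e}\prod_{e:j\to i}\frac{t_e}q
$$
It satisfies $\chi(\bk,\bl)\chi(\bl,\bk)=q^{(\bk,\bl)}$ and $\chi(\bk,\bk)=q^{(\bk,\bk)/2}$. The Cartan elements $h_{\bl}$ of $\CB_{\bm}$ obey $Fh_{\bl}=\chi(\hdeg F,\bl)h_{\bl}F$. If we write the coproduct of \cite[Subsection 3.7]{N} as $\Delta_{\bm}(F)=\sum F_1h_{\hdeg F_2}\otimes F_2$, then we set $\delta(F)=\sum F_1\otimes F_2$.

\begin{theorem}
\label{thm:old}
(\cite[Section 3]{N}) Let $\bm\in\BR^I$ and $\bth\in\BQ^I_{>0}$.
\begin{enumerate}[label=(\roman*),leftmargin=*]
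\item $\CA^\pm_{\leq\bm}$ and $\CB^\pm_{\bm}$ are algebras with finite-dimensional bigraded pieces, and the pairing of $\CB^+_{\bm}$ with $\CB^-_{\bm}$ is perfect in each degree.
\item Multiplication in increasing order of $r$ gives isomorphisms:
$$
\bigotimes_{r\leq0}^\rightarrow\CB^\pm_{\bm+r\bth}\cong\CA^\pm_{\leq\bm}\qquad\text{and}\qquad\bigotimes_r^\rightarrow\CB^\pm_{\bm+r\bth}\cong\CA^\pm
$$
under which the pairing is the tensor product of the pairings of the factors.
\item The map $\delta:\CB^+_{\bm}\to\CB^+_{\bm}\otimes\CB^+_{\bm}$ satisfies $\langle F,GG'\rangle=\langle\delta(F),G\otimes G'\rangle$, and it is multiplicative for the product:
$$
(F_1\otimes F_2)(F_1'\otimes F_2')=\chi(\hdeg F_1',\hdeg F_2)^{-1}F_1F_1'\otimes F_2F_2'
$$
\end{enumerate}
\end{theorem}

The tensors $\CR'$ and $\CR'_{\bm}$ are the canonical tensors of the respective pairings, so (ii) implies \eqref{eqn:old}. Only rational $\bm$ and $r$ are treated in \cite{N}, but the real case follows. Indeed, in degrees $|\bn|\leq N$, all the objects above depend only on the signs and the relative order of the numbers $\frac{d-\bm\cdot\bn}{\bth\cdot\bn}$, for $0<|\bn|\leq N$ and $d\in\BZ$. These are constant on the faces of a locally finite arrangement of rational hyperplanes, and every face contains a rational $\bm$.

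\section{Strings and Kac polynomials}
\label{sec:kac}

\subsection{}
A \textbf{string} of color $i$ and length $k$ is a set of variables of color $i$ of the form:
$$
X=\{x_1,\dots,x_k\},\qquad\text{where }x_r=q^{r-1}x\text{ for all }r\in\BZ
$$
We call $x$ its head. Likewise, $Y=\{y_1,\dots,y_l\}$ will denote a string of color $j$, length $l$ and head $y$. We put $\zeta(X/Y)=\prod_{r,s}\zeta_{ij}(x_r/y_s)$.

An \textbf{$I$-partition} $\lambda\vdash\bn$ consists of a partition of each $n_i$. We view it as a collection of strings with independent heads, one for each part, and write $F_\lambda$ for the value of $F\in\CS_{\bn}$ on these strings. Let $\mult_{i,k}(\lambda)$ be the number of strings of color $i$ and length $k$. The group $\Aut\lambda$ permutes strings of equal color and length. Define:
$$
W_{X,Y}=\prod_{\gamma:i\to j}\ \prod_{r<s}(y_s-t_\gamma x_r)\prod_{r>s}(y_{s+1}-t_\gamma x_r)
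$$
where $1\leq r\leq k$ and $1\leq s\leq l$. Up to $\doteq$, this is the product of the arrow factors of $\zeta_{ij}(x_r/y_s)$ for $r<s$ and of $\zeta_{ji}(y_s/x_r)$ for $r>s$. In particular $W_{X,Y}\doteq W_{Y,X}$. Since $y_{s+1}-t_\gamma x_r=q(y_s-t_\gamma x_{r-1})$, we have:
\begin{equation}
\label{eqn:w}
W_{X,Y}\doteq\prod_{\gamma:i\to j}\begin{cases}\prod_{r=1}^{k-1}\prod_{s=1}^l(y_s-t_\gamma x_r)&\text{if }k\geq l\\[2pt]\prod_{r=1}^k\prod_{s=2}^l(y_s-t_\gamma x_r)&\text{if }k\leq l\end{cases}
\end{equation}

\begin{lemma}
\label{lem:wheel}
For any $F\in\CS_{\bn}$, the product of the $W_{X,Y}$ over all unordered pairs of distinct strings of $\lambda$ divides $F_\lambda$.
\end{lemma}

\begin{proof}
The factors for different pairs are coprime, so we may fix one pair and assume that $k\geq l$. First specialize only $X$. For any remaining variable $z_{jb}$ and any $r<k$, condition \eqref{eqn:wheel} applied to $x_r,x_{r+1}$ gives divisibility by $\prod_\gamma(z_{jb}-t_\gamma x_r)$. These products are coprime for different $(r,b)$. Now specialize the other strings and use \eqref{eqn:w}.
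\end{proof}

The following algebra is obtained by testing the condition ``slope $\leq\bzero$'' only along strings.

\begin{definition}
Let $\CS^\circ_{\bn}$ be the set of $F\in\CS_{\bn}$ such that, whenever some of the variables are specialized to a string $X$ and the others are left free, we have:
\begin{equation}
\label{eqn:string bound}
\deg_xF\leq\langle k\bs^i,\bn-k\bs^i\rangle
\end{equation}
We write $\CS^\circ=\bigoplus_{\bn}\CS^\circ_{\bn}$.
\end{definition}

The right-hand side of \eqref{eqn:string bound} is a sum over pairs formed by an entry of $X$ and a variable outside $X$. A pair whose second member has color $j$ contributes $\#_{ij}$. This is precisely the degree in $x$ of both $\zeta_{ij}(x/z)$ and $\zeta_{ji}(z/x)$.

\begin{proposition}
\label{prop:stable}
$\CS^\circ$ is a subalgebra, which is preserved by all the $\partial_G$. It contains $\CA^+_{\leq\bm}$ whenever all entries of $\bm$ are $\leq0$.
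\end{proposition}

\begin{proof}
Specialize $F*F'$ at a string $X$. Since $\zeta_{ii}(q)=0$, a summand vanishes if it sends $x_{r+1}$ to $F$ and $x_r$ to $F'$ for some $r$. So every surviving summand cuts $X$ into two (possibly empty) strings. The pairs lying within $F$, or within $F'$, are accounted for by \eqref{eqn:string bound} for that element. The other pairs are accounted for by their $\zeta$ factors, and the $\zeta$ factors between two entries of $X$ are constants. Thus $\CS^\circ$ is a subalgebra.

We have $\zeta_{i'i}(z/w)^{-1}\in(z/w)^{\#_{ii'}}\BF[[z/w]]$. So the operator $\partial_{f_{i',d}}$ of \eqref{eqn:partial} lowers the degree in $x$ by at least $k\#_{ii'}$, which is the amount by which it lowers the right-hand side of \eqref{eqn:string bound}. The last claim follows from \eqref{eqn:slope}.
\end{proof}

\subsection{}
For a bigraded space $V$, let $H_V=\sum\dim V_{\bn,d}\,u^d\bz^{\bn}$. The case $k=1$ of \eqref{eqn:string bound} bounds all exponents from above, so $H_{\CS^\circ}\in\BZ((u^{-1}))[[\bz]]$. In this ring, we set:
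$$
\Exp\Big[\sum_{\bn\neq\bzero,d}c_{\bn,d}u^d\bz^{\bn}\Big]=\prod_{\bn\neq\bzero,d}(1-u^d\bz^{\bn})^{-c_{\bn,d}}
$$
and write $\Log$ for the inverse operation. Let $\bn_r=\bn_r(\lambda)\in\nn$ count the strings of $\lambda$ of length $\geq r$, by color. Hua's formula \cite{Hua} states that:
\begin{equation}
\label{eqn:hua}
\sum_{\bn}\sum_{\lambda\vdash\bn}\frac{u^{\sum_r(\langle\bn_r,\bn_r\rangle-\bn_r\cdot\bn_r)}\,\bz^{\bn}}{\prod_{i,k}\prod_{p=1}^{\mult_{i,k}(\lambda)}(1-u^{-p})}=\Exp\Big[\sum_{\bn\neq\bzero}\frac{A_{Q,\bn}(u)}{u-1}\bz^{\bn}\Big]
\end{equation}
The next result is a trigonometric version of a computation in \cite{MW}. The filtration in its proof goes back to \cite{FHHSY}, and appears for general quivers in \cite{JN1,JN2}, together with the elements $T_{\bk}$ below.

\begin{proposition}
\label{prop:hua}
If $\bc=(1-\#_{ii})_{i\in I}$, then:
$$
H_{\CS^\circ}=\Exp\Big[\sum_{\bn\neq\bzero}\frac{u^{\bc\cdot\bn}A_{Q,\bn}(u)}{u-1}\bz^{\bn}\Big]
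$$
\end{proposition}

\begin{proof}
For $\bk\in\nn$, consider the following Laurent polynomial in $\bk$ variables:
$$
T_{\bk}=\prod_{i\in I}\ \prod_{a\neq b}\left(1-\frac{qz_{ia}}{z_{ib}}\right)\prod_{a}z_{ia}^{\langle\bs^i,\bk-\bs^i\rangle-k_i+1}
$$
It vanishes on strings of length $\geq2$, and its degree in $z_{ia}$ is exactly $\langle\bs^i,\bk-\bs^i\rangle$. Hence $pT_{\bk}\in\CS^\circ$ for any color-symmetric polynomial $p$ in the $z_{ia}^{-1}$. Note also that $\vdeg T_{\bk}=\langle\bk,\bk\rangle-\bk\cdot\bk+\bc\cdot\bk$.

Fix $\lambda\vdash\bn$, and let us evaluate the element:
$$
P=(p_1T_{\bn_1})*(p_2T_{\bn_2})*\cdots\in\CS^\circ_{\bn},\qquad\bn_r=\bn_r(\lambda)
$$
at an $I$-partition $\mu$. In a non-zero summand, each factor receives at most one entry of each string, and the entries of a string go to the factors in increasing order. Counting the variables in the first $r$ factors gives $\bn_1(\lambda)+\dots+\bn_r(\lambda)\leq\bn_1(\mu)+\dots+\bn_r(\mu)$. So $P_\mu=0$ unless $\mu\leq\lambda$ in the dominance order, color by color. If $\mu=\lambda$, these inequalities are equalities. Then only one summand survives, in which the $r$-th factor receives the $r$-th entries of the strings. Therefore:
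\begin{equation}
\label{eqn:leading}
P_\lambda=D_\lambda\prod_rp_r(r\text{-th entries of the strings})
\end{equation}
where $D_\lambda$ is the value of $P_\lambda$ when all $p_r=1$. The count of pairs from the proof of Proposition \ref{prop:stable} shows that $\deg_xD_\lambda$ is equal to the bound \eqref{eqn:string bound}, for every string $X$.

Let us factor $D_\lambda$. The entries of a single string contribute a non-zero constant to the $\zeta$ factors. Two strings $X,Y$ with $k\geq l$ contribute $W_{X,Y}$ through the arrow factors. If they have the same color, they also contribute, up to $\doteq$:
\begin{multline*}
\prod_{s=1}^l\left[(y_s-x_{s-1})(y_s-x_{s+1})\prod_{r=1}^{s-1}\frac{y_s-x_{r-1}}{y_s-x_r}\prod_{r=s+1}^k\frac{y_s-x_{r+1}}{y_s-x_r}\right]\\=\prod_{s=1}^l(y_s-x_0)(y_s-x_{k+1})
\end{multline*}
The latter $2l$ linear factors are distinct, and coprime to $W_{X,Y}$. When one of them vanishes, the entries of $X$ and $Y$ can be regrouped into two strings, of lengths $(k+s,l-s)$ or $(k+l+1-s,s-1)$. The resulting $I$-partition strictly dominates $\lambda$.

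Refine the dominance order to a total order $\prec$, and let:
$$
\CS^\circ_{\preceq\lambda}=\{F\in\CS^\circ_{\bn}\text{ such that }F_\mu=0\text{ for all }\mu\succ\lambda\}
$$
If $F\in\CS^\circ_{\preceq\lambda}$, then Lemma \ref{lem:wheel} and the previous paragraph show that $D_\lambda$ divides $F_\lambda$. By \eqref{eqn:string bound}, the quotient lies in the ring $R_\lambda$ of $\Aut\lambda$-invariant polynomials in the inverses of the heads.

Conversely, the products of the $p_r$ in \eqref{eqn:leading} span a subring of $R_\lambda$. It contains the power sums of the inverse heads of the strings of color $i$ and length $\geq r$, for all $i$ and $r$. Taking differences, it contains the power sums for length exactly $r$, so it is all of $R_\lambda$. Thus $F\mapsto F_\lambda$ maps $\CS^\circ_{\preceq\lambda}$ onto $D_\lambda R_\lambda$, and its kernel is the previous step of the filtration. For the smallest $\lambda$ this map is injective, since all strings have length 1.

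We conclude that $H_{\CS^\circ}$ is the sum of the Hilbert series of the $D_\lambda R_\lambda$. As $\vdeg D_\lambda=\sum_r\vdeg T_{\bn_r}$, this is the left-hand side of \eqref{eqn:hua} with $\bz^{\bn}$ replaced by $u^{\bc\cdot\bn}\bz^{\bn}$.
\end{proof}

\begin{proposition}
\label{prop:free}
If all entries of $\bm$ are $\leq0$, then there is a bigraded subspace $C\subset\CS^\circ$, finite-dimensional in each horizontal degree, such that multiplication gives an isomorphism $\CA^+_{\leq\bm}\otimes C\cong\CS^\circ$.
\end{proposition}

\begin{proof}
Fix $\bth$. Let $L^\pm=\CA^\pm_{\leq\bm}$, and let $M^\pm$ be the span of the ordered products of elements of the $\CB^\pm_{\bm+r\bth}$ with $r>0$. By Theorem \ref{thm:old}, we have $\CA^\pm=L^\pm\otimes M^\pm$ compatibly with the pairing. Put $C=\CS^\circ\cap M^+$. In horizontal degree $\bn$, the vertical degrees of $M^+$ are $\geq\bm\cdot\bn$, while those of $\CS^\circ$ are bounded above. So $C_{\bn}$ is finite-dimensional. Proposition \ref{prop:stable} gives $L^+C\subset\CS^\circ$.

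For the opposite inclusion, write $F\in\CS^\circ$ as a finite sum $\sum_sa_sb_s$, where the $a_s\in L^+$ are homogeneous and linearly independent, and $b_s\in M^+$. Choose an index $o$ for which $|\hdeg a_o|$ is maximal, and a homogeneous $G\in L^-$ with $\langle a_s,G\rangle=\delta_{so}$. For homogeneous $a'\in L^-$ and $b'\in M^-$, we have:
$$
\langle\partial_GF,a'b'\rangle=\sum_s\langle a_s,Ga'\rangle\langle b_s,b'\rangle
$$
By maximality, this vanishes unless $a'$ is a scalar, and for $a'=1$ it equals $\langle b_o,b'\rangle$. Hence $b_o=\partial_GF$, which lies in $\CS^\circ$ by Proposition \ref{prop:stable}. Subtract $a_ob_o\in L^+C$ from $F$ and use induction on the number of summands.
\end{proof}

The last step is modeled on the way in which stable Higgs bundles are counted in \cite{Me,MS}: two series which differ by a factor with polynomial coefficients have logarithms with the same tails.

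\begin{proof}[Proof of Theorem \ref{thm:main}(a)]
After a shift, we may assume that all entries of $\bm$ are $\leq0$. Take $\bth=(1,\dots,1)$. Any $(\bn,d)$ with $\bn\neq\bzero$ satisfies $d=(\bm+r\bth)\cdot\bn$ for exactly one $r$. So we may define integers $\Omega_{\bn,d}$ by requiring that for all $r$:
$$
\Log H_{\CB^+_{\bm+r\bth}}=\sum_{d=(\bm+r\bth)\cdot\bn}\Omega_{\bn,d}\,u^d\bz^{\bn}
$$
The shift by $\bth$ gives $\Omega_{\bn,d+|\bn|}=\Omega_{\bn,d}$. Theorem \ref{thm:old} and Propositions \ref{prop:hua}, \ref{prop:free} imply:
$$
\sum_{\bn\neq\bzero}\frac{u^{\bc\cdot\bn}A_{Q,\bn}(u)}{u-1}\bz^{\bn}=\sum_{d\leq\bm\cdot\bn}\Omega_{\bn,d}\,u^d\bz^{\bn}+\Log H_C
$$
The coefficient of $\bz^{\bn}$ in $H_C$, and thus in $\Log H_C$, is a Laurent polynomial in $u$. Comparing the coefficients of $u^d\bz^{\bn}$ for $d\ll0$, we find $\Omega_{\bn,d}=A_{Q,\bn}(1)$. By periodicity, this holds for all $d$. It remains to take $r=0$.
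\end{proof}

\section{Positivity of the pairing}
\label{sec:positive}

\subsection{}
\label{sub:embedding}
Choose algebraically independent complex numbers $q,t_e$ such that:
$$
0<q<1\qquad\text{and}\qquad|t_e|=q^{\frac12}
$$
as suggested by the Weil numbers of a curve. This embeds $\BF$ in $\BC$. Complex conjugation preserves $\BF$, because $\bar t_e=q/t_e$. The \textbf{center} of a string $X$ is $c_X=q^{\frac{k-1}2}x$.

\begin{lemma}
\label{lem:poles}
Let $F\in\CS_{\bn}$, and order the strings of $\lambda\vdash\bn$ in any way. Then:
$$
\frac{F_\lambda}{\prod_{X<Y}\zeta(X/Y)}
$$
has only the following poles at non-zero values of the heads, for pairs $X<Y$:
\begin{itemize}[leftmargin=*]
\item poles along divisors on which $|c_X/c_Y|\geq q^{-\frac12}$;
\item if $i=j$, at most simple poles at $x=q^sy$ for $\max(1,l-k+1)\leq s\leq l$. On these divisors we have $|c_X/c_Y|\leq q$.
\end{itemize}
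\end{lemma}

\begin{proof}
By Lemma \ref{lem:wheel}, it suffices to find the zeroes of $\zeta(X/Y)/W_{X,Y}$. By \eqref{eqn:w}, the arrow factors which remain are the $y_s-t_\gamma x_k$ if $k\geq l$, and the $y_1-t_\gamma x_r$ if $k\leq l$. They vanish when $c_Y/c_X$ equals $t_\gamma q^{\frac{k+l}2-s}$ and $t_\gamma q^{\frac{l-k}2+r-1}$, respectively. The exponents of $q$ are $\geq0$, so these zeroes belong to the first bullet.

If $i=j$, the other factors telescope to $\prod_{s=1}^l\frac{y_s-x_0}{y_s-x_k}$. After cancellation, its zeroes are those in the second bullet, and there $c_X/c_Y=q^{s+\frac{k-l}2}$ has exponent $\geq1$.
\end{proof}

\subsection{}
Let $\zeta^\circ_{ii}(x)=\zeta_{ii}(x)/(1-x/q)$, and define for $k\geq1$:
$$
\eta_{i,k}=\zeta_{ii}^\circ(q)\zeta_{ii}(q^{-1})\prod_{p=2}^k\zeta_{ii}(q^p)\zeta_{ii}(q^{-p})
$$
These numbers are positive. Indeed, a loop $e$ contributes $-x|1-(t_ex)^{-1}|^2\neq0$ to $\zeta_{ii}(x)$ for $x\in q^{\BZ}$, and these contributions come in pairs $x,x^{-1}$. The remaining factors are $\frac1{1-q}$ and $\frac{1-q^{p-1}}{1-q^p}$ for $p\neq0,1$. Let $\kappa_\lambda>0$ be the product of the numbers $(\eta_{i,1}\cdots\eta_{i,k-1})^{-1}$ over all strings of $\lambda$.

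The next formula is a Plancherel formula in the style of \cite{HO}. A closely related sum over strings is used in \cite[Section 3]{NW} to construct the pairing. We include a proof, since we need the exact contours and signs.

\begin{proposition}
\label{prop:plancherel}
For any $F\in\CA^+$ and $G\in\CA^-$ in $\bn$ variables, we have:
\begin{equation}
\label{eqn:plancherel}
\langle F,G\rangle=\sum_{\lambda\vdash\bn}\frac{\kappa_\lambda}{|\Aut\lambda|}\int_{\text{all }|c_X|=1}\frac{F_\lambda G_\lambda}{\prod_{X\neq Y}\zeta(X/Y)}
\end{equation}
\end{proposition}

\begin{proof}
The integrands are holomorphic on the contours, by Lemma \ref{lem:poles} applied to $F$ and $G$ with opposite orders. We use induction on $|\bn|$, the case $\bn=\bzero$ being trivial. We may assume that $G=f_{i,d}G'$, which is the shuffle product $G'*z^d$. Since $\zeta_{ii}(q)=0$, only the last entry of a string can be sent to the factor $z^d$. So $G_\lambda=\sum_XG_\lambda^X$, where $X$ runs over the strings of color $i$, and:
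$$
G_\lambda^X=x_k^d\cdot G'(X^-,\text{other strings})\cdot\zeta(X^-/x_k)\prod_{Y\neq X}\zeta(Y/x_k),\qquad X^-=X\backslash x_k
$$
On the other hand, \eqref{eqn:partial} and the induction hypothesis give, for small $\varepsilon$:
$$
\langle F,G\rangle=\sum_{\nu\vdash\bn-\bs^i}\frac{\kappa_\nu}{|\Aut\nu|}\int_{|c_Y|=1}\int_{|z|=\varepsilon}\frac{z^dF(z,\nu)G'_\nu}{\prod_Y\zeta(z/Y)\prod_{Y\neq Y'}\zeta(Y/Y')}
$$
Move $z$ to the unit circle. By Lemma \ref{lem:poles}, with $\{z\}$ as the first string, the only poles we cross are at $z=y_{l+1}$ for the strings $Y$ of color $i$. Outside a set of heads of measure zero, these poles are distinct and simple.

The integral over $|z|=1$ has the integrand:
\begin{equation}
\label{eqn:integrand}
\frac{F_\lambda G_\lambda^X}{\prod_{Z\neq Z'}\zeta(Z/Z')}
\end{equation}
where $\lambda$ is obtained by adding the string $X=\{z\}$ to $\nu$, and $Z,Z'$ run over the strings of $\lambda$.

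At the pole $z=y_{l+1}$, let $\lambda$ be obtained from $\nu$ by lengthening $Y$ to $X=Y\cup\{y_{l+1}\}$. Crossing this pole replaces the factor $\zeta(z/Y)$ by $\zeta^\circ_{ii}(q)\prod_{p=2}^l\zeta_{ii}(q^p)$, because the residue of $\frac{dz}{z(1-z/y_{l+1})}$ is $-1$. As $\zeta(Y/z)=\prod_{p=1}^l\zeta_{ii}(q^{-p})$ there, the resulting integrand is $\eta_{i,l}^{-1}$ times \eqref{eqn:integrand}. However, its contour is $|c_X|=q^{\frac12}$. Up to a constant, the integrand equals:
$$
z^d\cdot\frac{F_\lambda}{\prod_Z\zeta(X/Z)\prod_{Z<Z'}\zeta(Z/Z')}\cdot\frac{G'_\nu}{\prod_Z\zeta(Z/Y)\prod_{Z<Z'}\zeta(Z'/Z)}
$$
where now $Z,Z'$ run over the strings common to $\lambda$ and $\nu$. For $q^{\frac12}\leq|c_X|\leq1$, both $|c_X/c_Z|$ and $|c_Z/c_Y|$ lie in $[q^{\frac12},1]$. So both fractions are holomorphic by Lemma \ref{lem:poles}, and we may move the contour to $|c_X|=1$.

Finally, the coefficients match, since:
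$$
\frac{\kappa_\nu\mult_{i,l}(\nu)}{\eta_{i,l}|\Aut\nu|}=\frac{\kappa_\lambda\mult_{i,l+1}(\lambda)}{|\Aut\lambda|}
$$
for a lengthened string, and $\kappa_\nu/|\Aut\nu|=\kappa_\lambda\mult_{i,1}(\lambda)/|\Aut\lambda|$ for a new string. Thus each pair $(\lambda,X)$ contributes the integral of \eqref{eqn:integrand} with weight $\kappa_\lambda/|\Aut\lambda|$. Summing over $X$ gives \eqref{eqn:plancherel}.
\end{proof}

\subsection{}
Let $\mu_{ij}(x)=(-x)^{\#_{ij}-\#_{ji}}=\mu_{ji}(x^{-1})$. Let $M_{\bn}$ be the product of the $\mu_{ij}(z_{ia}/z_{jb})$ over all unordered pairs of variables. With a bar denoting conjugation of coefficients, we define:
$$
F^\dagger=\bar F(\dots,z_{ia}^{-1},\dots)\cdot M_{\bn}\qquad\text{for }F\in\CS_{\bn}
$$

\begin{theorem}
\label{thm:positive}
The map $\dagger$ is an antilinear ring isomorphism $\CA^+\to\CA^-$, which takes $\CB^+_{\bm}$ onto $\CB^-_{\bm}$. The form $(F|F')=\langle F,F'^\dagger\rangle$ is Hermitian and positive definite.
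\end{theorem}

\begin{proof}
From $\bar t_e=q/t_e$ we obtain:
\begin{equation}
\label{eqn:conjugate}
\bar\zeta_{ij}(x^{-1})\mu_{ij}(x)=\zeta_{ji}(x^{-1})
\end{equation}
This implies $(F*F')^\dagger=F'^\dagger*F^\dagger$. As $\dagger$ is an involution which permutes the generators of $\CS$, it gives an isomorphism $\CA^+\to\CA^-$. The degree of $M_{\bn}$ in any $\bk$ of the variables is $\langle\bk,\bn-\bk\rangle-\langle\bn-\bk,\bk\rangle$. So $\dagger$ exchanges the two conditions in \eqref{eqn:slope} and negates $\vdeg$, which proves the claim about $\CB^\pm_{\bm}$.

If $|c_X|=1$, then $z\mapsto\bar z^{-1}$ permutes the entries of $X$. Hence on the contours of \eqref{eqn:plancherel} we have $(F'^\dagger)_\lambda=\overline{F'_\lambda}\,(M_{\bn})_\lambda$. For the same reason, \eqref{eqn:conjugate} and $\mu_{ii}=1$ give:
$$
\prod_{X\neq Y}\zeta(X/Y)=(M_{\bn})_\lambda\prod_{X<Y}|\zeta(X/Y)|^2
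$$
Therefore:
$$
(F|F')=\sum_{\lambda\vdash\bn}\frac{\kappa_\lambda}{|\Aut\lambda|}\int_{\text{all }|c_X|=1}\frac{F_\lambda\overline{F'_\lambda}}{\prod_{X<Y}|\zeta(X/Y)|^2}
$$
Every summand is a positive semi-definite Hermitian form, and the one in which all strings have length 1 is definite.
\end{proof}

\section{Quantum Borcherds algebras}
\label{sec:borcherds}

\subsection{}
\label{sub:datum}
A \textbf{Borcherds datum} is a set $J$ with a map $a\mapsto\alpha_a\in\nn\backslash\bzero$, whose fibers are finite, such that:
\begin{equation}
\label{eqn:datum}
(\alpha_a,\alpha_a)\leq2\qquad\text{and}\qquad(\alpha_a,\alpha_b)\leq0\quad\text{for }a\neq b
\end{equation}
Let $U_q(\fn_J)$ be the $\BF$-algebra with generators $\sE_a$ of degree $\alpha_a$, and relations:
\begin{equation}
\label{eqn:serre}
\ad_a^{1-(\alpha_a,\alpha_b)}(\sE_b)=0\qquad\text{if }a\neq b,\text{ and }(\alpha_a,\alpha_a)=2\text{ or }(\alpha_a,\alpha_b)=0
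\end{equation}
where $\ad_a(x)=\sE_ax-\chi(\deg x,\alpha_a)^{-1}x\sE_a$. At $q=t_e=1$, these relations define the positive half $\fn_J$ of a Borcherds algebra \cite{Bo}.

The graded dimension of $\fn_J$ determines the datum. Indeed, let $J'\subset J$ consist of those $a$ with $|\alpha_a|<|\bn|$. Then the number of $a$ with $\alpha_a=\bn$ is $\dim\fn_{J,\bn}-\dim\fn_{J',\bn}$, and we may use induction on $|\bn|$.

The free algebras on the symbols $\sE_a$ and $\sF_a$ are paired by:
\begin{equation}
\label{eqn:words}
\Gamma_{a_1\dots a_k,b_1\dots b_k}=\langle\sE_{a_1}\cdots\sE_{a_k},\sF_{b_1}\cdots\sF_{b_k}\rangle=\sum_\sigma\prod_{\substack{p<p'\\\sigma(p)>\sigma(p')}}\chi(\alpha_{a_{p'}},\alpha_{a_p})^{-1}
\end{equation}
where $\sigma$ runs over the permutations with $b_{\sigma(p)}=a_p$ for all $p$. Words of different lengths are orthogonal. We will use the following quantum version of the Gabber-Kac theorem.

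\begin{theorem}
\label{thm:gk}
(\cite{Kang,KaT}, see also \cite{SV}) Let $J$ be a Borcherds datum and let $q$ be transcendental. The left radical of \eqref{eqn:words} is the ideal generated by \eqref{eqn:serre}, and $U_q(\fn_J)$ has the same graded dimension as $U(\fn_J)$.
\end{theorem}

The references treat the symmetric bicharacter $q^{(\bk,\bl)/2}$. Our $\chi$ differs from it by an alternating bicharacter. After adjoining $q^{\frac12}$, this is removed by the usual cocycle twist, which only rescales words. The right radical is given by the same relations for the transpose of $\chi$. The canonical tensor of the pairing between the two quotients is the \textbf{quasi-$R$-matrix}.

\subsection{}
Let $D^\pm_{\bn}\subset\CB_{\bm|\pm\bn}$ be the span of all products of two elements of non-zero degrees, and let $P^\pm_{\bn}\subset\CB_{\bm|\pm\bn}$ be the annihilator of $D^\mp_{\bn}$. By Theorem \ref{thm:old}, $P^+_{\bn}$ is the space of \textbf{primitive} elements, for which $\delta(F)=F\otimes1+1\otimes F$.

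Suppose that $\sE_a\in P^+_{\alpha_a}$ and $\sF_a\in P^-_{\alpha_a}$ satisfy $\langle\sE_a,\sF_b\rangle=\delta_{ab}$. Then their products are paired by \eqref{eqn:words}. Indeed, $\sF_{b_1}$ annihilates all products of two or more of the $\sE_a$, so Theorem \ref{thm:old}(iii) gives:
$$
\langle\sE_{a_1}\cdots\sE_{a_k},\sF_{b_1}G\rangle=\sum_{p'\,:\,a_{p'}=b_1}\ \prod_{p<p'}\chi(\alpha_{a_{p'}},\alpha_{a_p})^{-1}\langle\sE_{a_1}\cdots\widehat{\sE}_{a_{p'}}\cdots\sE_{a_k},G\rangle
$$
and \eqref{eqn:words} follows by induction.

\begin{proof}[Proof of Theorem \ref{thm:main}(b)]
By Theorem \ref{thm:positive}, $P^+_{\bn}$ is the orthogonal complement of $D^+_{\bn}$ for a positive definite form. Hence $\CB_{\bm|\bn}=P^+_{\bn}\oplus D^+_{\bn}$. Choose a homogeneous orthogonal basis $\{\sE_a\}_{a\in J}$ of $\bigoplus_{\bn\neq\bzero}P^+_{\bn}$, put $\alpha_a=\hdeg\sE_a$, and let:
$$
\sF_a=\frac{\sE_a^\dagger}{(\sE_a|\sE_a)}\in P^-_{\alpha_a}
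$$
The $\sE_a$ generate $\CB^+_{\bm}$, and the $\sF_a$ generate $\CB^-_{\bm}$. Since the pairing is non-degenerate, these algebras are the quotients of the free algebras by the radicals of \eqref{eqn:words}. The same holds for the subalgebras generated by any subset of $J$, because words in different multisets of letters are orthogonal.

Let us prove \eqref{eqn:datum}. For $a\neq b$, the elements $\sE_a\sE_b$ and $\sE_b\sE_a$ both have square norm $N=(\sE_a|\sE_a)(\sE_b|\sE_b)$, and their inner product is $N\chi(\alpha_b,\alpha_a)^{-1}$. The Cauchy-Schwarz inequality gives:
$$
1\leq|\chi(\alpha_b,\alpha_a)|=q^{\frac{(\alpha_a,\alpha_b)}2}
$$
As $q<1$, this means that $(\alpha_a,\alpha_b)\leq0$.

We prove the other inequality by induction on $|\alpha_a|$. Let $\bn=\alpha_a$, and suppose that $J'=\{b\text{ such that }|\alpha_b|<|\bn|\}$ is a Borcherds datum. By Theorem \ref{thm:gk}, it generates a subalgebra with the graded dimension of $U(\fn_{J'})$. This subalgebra coincides with $\CB^+_{\bm}$ in all degrees $\bk<\bn$, and with $D^+_{\bn}$ in degree $\bn$. Taking $\Log$ and using part (a), we get:
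$$
A_{Q,\bn}(1)=\dim\fn_{J',\bn}+\dim P^+_{\bn}>0
$$
By Kac's theorem \cite{Kac}, $\bn$ is a root of $Q$, and so $(\bn,\bn)\leq2$.

Thus $J$ is a Borcherds datum, and Theorem \ref{thm:gk} shows that $\CB^+_{\bm}\cong U_q(\fn_J)$. The isomorphism respects the pairings, so it takes $\CR'_{\bm}$ to the quasi-$R$-matrix. By part (a), $\fn_J$ has the same graded dimension as $\fn_{\bm}$.

It remains to see that $\fn_{\bm}$ comes from a Borcherds datum, which must then be $J$ by Subsection \ref{sub:datum}. For this we use the characterization in \cite[Sections 2 and 3]{Bo}. A graded real Lie algebra with finite-dimensional pieces, an invariant form and a Chevalley involution is a Borcherds algebra (up to its Cartan part) precisely when the associated contravariant form is positive definite in non-zero degrees. Its simple root vectors are then a homogeneous orthonormal basis of the orthogonal complement of the commutators in the positive half. The $\BZ^I$-graded Borcherds algebra with positive half $\fn_Q$ and Cartan part $\BR^I$ has these structures. They restrict to the sum of its pieces of degrees $\bn$ with $\bm\cdot\bn\in\BZ$, whose positive half is $\fn_{\bm}$.
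\end{proof}

The whole double $\CB_{\bm}$ is now determined. The generators satisfy:
$$
\Delta_{\bm}(\sE_a)=\sE_a\otimes1+h_{\alpha_a}\otimes\sE_a,\qquad\Delta_{\bm}(\sF_a)=\sF_a\otimes h_{-\alpha_a}+1\otimes\sF_a
$$
where $h_{\pm\bn}$ are the Cartan elements of the two halves, as in \cite{N}. So the relation of the Drinfeld double reads $[\sE_a,\sF_b]=\delta_{ab}(h_{-\alpha_a}-h_{\alpha_a})$.

\section{Consequences}
\label{sec:consequences}

\subsection{}
We start by making the factorization explicit.

\begin{proof}[Proof of Theorem \ref{thm:rays}]
Suppose that $(\bn,d)$ and $(\bn',d')$ give the same value of $r=\frac{d-\bm\cdot\bn}{\bth\cdot\bn}$. Then the assumption on $\bm$ forces $(\bth\cdot\bn')(\bn,d)=(\bth\cdot\bn)(\bn',d')$. So each non-trivial factor is supported on the multiples of a unique indivisible vector $(\alpha,d)$, and its Lie algebra is $\bigoplus_{k\geq1}\fn_{Q,k\alpha}$. On these degrees, $\chi(k\alpha,l\alpha)=q^{kl(\alpha,\alpha)/2}$.

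If $(\alpha,\alpha)>0$, then $k\alpha$ can be a root only for $k=1$. In that case it is real and $A_{Q,\alpha}=1$, so there is one generator. If $(\alpha,\alpha)=0$, then $\chi=1$ and \eqref{eqn:serre} says that the generators commute. If $(\alpha,\alpha)<0$, there are no relations. In the last two cases, the numbers of generators follow from Theorem \ref{thm:main}(a). In all three cases, the $R$-matrix is read off from \eqref{eqn:words}.
\end{proof}

\begin{corollary}
As a horizontally graded algebra with a pairing, $\CB^+_{\bm}$ depends only on the lattice $\{\bn\in\BZ^I\text{ such that }\bm\cdot\bn\in\BZ\}$. The space of primitive elements of $\CB_{\bzero|\bn}$ has dimension $C_{Q,\bn}(1)$, where $C_{Q,\bn}$ is the cuspidal polynomial of \cite{BoS}. If $Q$ has one vertex and $g\geq2$ loops, then every $\CB^+_{\bm}$ is a free algebra.
\end{corollary}

\begin{proof}
The first claim holds for $\fn_{\bm}$. The second holds because $\fn_Q$ has $C_{Q,\bn}(1)$ simple root vectors of degree $\bn$, by \cite{BoS,DHS} (the cuspidal and absolutely cuspidal polynomials agree at 1). For the third, the Cartan form is negative definite, so \eqref{eqn:serre} imposes no relations.
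\end{proof}

\subsection{}
It is asked in \cite[Problem 4.2]{N} whether $\CB_{\bm}$ is always isomorphic to the slope $\bzero$ algebra of another quiver $Q'$. For cyclic quivers this is true, with an isomorphism which is \textbf{graded}: it takes degree $\bn'$ to degree $\phi(\bn')$, for an additive map $\phi$. In general, Borcherds algebras cannot be replaced by quivers in this way.

\begin{proposition}
Let $Q$ have type $\widehat D_4$, and let $\bm$ be $0$ on the central vertex and $\frac12$ on the other four. Then there is no quiver $Q'$ with a graded algebra isomorphism $\CB^+_{\bzero}(Q')\cong\CB^+_{\bm}(Q)$, over any common extension of the ground fields.
\end{proposition}

\begin{proof}
Such an isomorphism would imply, by Theorem \ref{thm:main}(a), that:
\begin{equation}
\label{eqn:compare}
\sum_{\phi(\bn')=\bn}A_{Q',\bn'}(1)=\dim\fn_{\bm,\bn}
\end{equation}
Let $\boldsymbol\delta=(2;1,1,1,1)$, for which $\dim\fn_{\bm,\boldsymbol\delta}=A_{Q,\boldsymbol\delta}(1)=5$. The roots of $\fn_{\bm}$ below $\boldsymbol\delta$ are the eight vectors $\beta=(1;\epsilon)$, where $\epsilon\in\{0,1\}^4$ has an even sum. They are real and simple, and form four pairs $\{\beta,\beta'=\boldsymbol\delta-\beta\}$ with $(\beta,\beta')=-2$.

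By \eqref{eqn:compare}, exactly one vertex $i_\beta$ of $Q'$ lies over each $\beta$. It has no loops, since $2\beta$ is not a root. By \eqref{eqn:serre}, the three words in $\sE_\beta,\sE_\beta,\sE_{\beta'}$ are linearly independent. If $i_\beta$ and $i_{\beta'}$ were joined by at most one edge, the corresponding graded piece of $\CB^+_{\bzero}(Q')$ would have dimension $\leq2$. So they are joined by at least two edges, and the sum of these two vertices contributes at least 2 to \eqref{eqn:compare} for $\bn=\boldsymbol\delta$. The four pairs give $8\leq5$, which is absurd.
\end{proof}

\subsection{}
Finally, let $q,t_e$ be elements of a subfield $\BK\subset\BC$ such that:
\begin{equation}
\label{eqn:special}
0<|q|<|t_e|<1\qquad\text{for all }e\in E
\end{equation}
for instance $t_e=q^{\frac12}$. Define the shuffle algebra over $\BK$ by the divisibility conditions \eqref{eqn:wheel}. The results recalled in Section \ref{sec:shuffle} remain valid, by \cite[Theorem 1.4]{NW} and \cite[Remark 3.23]{N}.

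\begin{theorem}
Under assumption \eqref{eqn:special}, Theorem \ref{thm:main}(a) holds. If moreover $q$ is transcendental, then Theorems \ref{thm:main}(b) and \ref{thm:rays} also hold.
\end{theorem}

\begin{proof}
Section \ref{sec:kac} only uses that $q$ is not a root of unity, that $t_\gamma\notin q^{\BZ}$, and that $t_\gamma/t_{\gamma'}\notin q^{\BZ\backslash0}$. All of these follow from \eqref{eqn:special}, which proves (a).

For (b), positivity is no longer available, so we deform. Adjoin indeterminates $c,c_e$ to $\BK$, and let $\CO=\BK[s]_{(s)}$. The parameters $q+sc$ and $t_e+sc_e$ are algebraically independent, and we mark the corresponding objects with a tilde. The elements of $\widetilde\CB^\pm_{\bm}$ with coefficients in $\CO$ form a subalgebra, which is free over $\CO$. Its reduction modulo $s$ embeds in $\CB^\pm_{\bm}$, because \eqref{eqn:wheel} and \eqref{eqn:slope} survive reduction. By (a), and its analogue for $\CB^-_{\bm}$ which follows from the perfect pairing, the embedding is an isomorphism. The rank of the multiplication map cannot increase under reduction, so:
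\begin{equation}
\label{eqn:semicontinuity}
\dim D^\pm_{\bn}\leq\dim\widetilde D^\pm_{\bn}
\end{equation}

We claim that equality holds, and that the pairing between $D^+_{\bn}$ and $D^-_{\bn}$ is perfect. Assume this in all degrees $\bk$ with $|\bk|<|\bn|$. Then $\CB_{\bm|\pm\bk}=P^\pm_{\bk}\oplus D^\pm_{\bk}$, and the $P^\pm_{\bk}$ are perfectly paired and have the generic dimension. So they have dual bases $\sE_a,\sF_a$, indexed by the same datum $J'$ as in the generic case. The spaces $D^\pm_{\bn}$ are spanned by words in these elements, which are paired by \eqref{eqn:words}. By Theorem \ref{thm:gk}, this pairing has rank $\dim U(\fn_{J'})_{\bn}=\dim\widetilde D^\pm_{\bn}$. Together with \eqref{eqn:semicontinuity}, this proves the claim.

Hence $\CB^\pm_{\bm}$ are generated by dual bases of primitive elements, indexed by the generic datum $J$. Theorem \ref{thm:gk} now gives (b), and Theorem \ref{thm:rays} follows as before.
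\end{proof}

The transcendence of $q$ holds whenever the parameters are characters of a torus. It enters only through Theorem \ref{thm:gk}, and we have not tried to remove it.

\end{document}
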